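\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{ex}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}

\begin{document}

\title{Surgeries on Legendrian Positive Braid Knots and Their Taut Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every rational surgery of slope $r<2g-1$ on a nontrivial positive braid knot of genus $g$ carries an $\R$-covered taut foliation and has left-orderable fundamental group. These manifolds are the negative contact surgeries on the Legendrian rainbow closure of the braid. The statement is the one predicted by the L-space conjecture, and the bound is sharp for L-space knots. For the proof we replace the braid matrices that define the augmentation variety by homeomorphisms of an interval. We show that solutions of the resulting equation produce foliations, and we construct solutions along a decomposable Lagrangian filling, two pinches at a time.
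\end{abstract}

\maketitle

\section{Introduction}

Closures of positive braids form the best understood family of Legendrian links. Their exact Lagrangian fillings can be assembled crossing by crossing \cite{CZ, EHK}, and Hughes showed that the two standard constructions agree on large families \cite{Hug}. The fillings are studied through one matrix equation, which has a factor for each letter of the braid word \cite{CGGS, Kal, Pan}; see \cite{Cas} for a recent survey. Less is known about the closed 3-manifolds obtained by surgery on these links. In this article we adapt the crossing-by-crossing method to settle two basic questions about them: whether they carry taut foliations, and whether their fundamental groups are left-orderable.

Let $\beta$ be a positive word of length $w$ in the Artin generators $\sigma_1,\dots,\sigma_{k-1}$ whose closure is a knot $K$. We call $K$ a positive braid knot. Its genus $g$ is realized by a fiber surface \cite{Sta}, and the Legendrian rainbow closure $\la(\beta)$ satisfies
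$$\tb(\la(\beta))=w-k=2g-1.$$
We write $S^3_r(K)$ for the result of Dehn surgery on $K$ with slope $r\in\mathbb{Q}$. The slopes $r<2g-1$ are exactly those lying below the contact framing of $\la(\beta)$.

\subsection{Surgeries below the contact framing}

The L-space conjecture of Boyer-Gordon-Watson and Juh\'asz \cite{BGW, Juh} asserts that three properties of an irreducible rational homology sphere are equivalent: not being a Heegaard Floer L-space, carrying a co-oriented taut foliation, and having left-orderable fundamental group. If $K$ is a nontrivial positive braid knot and $r<2g-1$, then $S^3_r(K)$ is not an L-space \cite{OS11}. The conjecture therefore predicts both a foliation and a left-order.

For torus knots the prediction follows from the theory of Seifert fibered spaces, which goes back to \cite{EHN}. Roberts' work on fibered knots provides foliations for $r<1$ \cite{Rob}. Krishna reached the full range $r<2g-1$ for positive 3-braids \cite{Kri20}. She later formulated the prediction for all positive braid knots and constructed foliations for $r<g+1$ when $g\geq 2$ \cite{Kri23}. Zhao's methods give the full range for certain fibered knots, among them the $(-2,3,2q+1)$-pretzel knots \cite{Zha}. To our knowledge, left-orderability has been established only for special families of knots or for smaller ranges of slopes; see for instance \cite{CD, Zha, Zun}. Our main result proves the whole prediction.

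\begin{theorem}\label{thm: main}
Let $K$ be a positive braid knot of genus $g\geq 1$ and let $r<2g-1$ be rational. Then $S^3_r(K)$ carries a co-oriented $\R$-covered taut foliation, and $\pi_1(S^3_r(K))$ is left-orderable.
\end{theorem}

Suppose that $K$ is an L-space knot, meaning that some positive surgery on it is an L-space. Then $S^3_r(K)$ is an L-space precisely when $r\geq 2g-1$ \cite{OS11}, and L-spaces carry no co-oriented taut foliations \cite{Bow, KR, OS04}. So the bound in Theorem \ref{thm: main} cannot be improved. Moreover, Nie proved that an L-space obtained by surgery on a $(1,1)$-knot in $S^3$ has a fundamental group that is not left-orderable \cite{Nie}. These facts give the following consequence.

\begin{corollary}\label{cor: Lspace}
Let $K$ be a nontrivial positive braid knot which is an L-space knot. For every $r\in\mathbb{Q}$, the manifold $S^3_r(K)$ carries a co-oriented taut foliation if and only if it is not an L-space, and in that case its fundamental group is left-orderable. If $K$ is also a $(1,1)$-knot, then the three properties in the L-space conjecture are equivalent for every surgery on $K$.
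\end{corollary}

The hypothesis of braid positivity holds for all but one of the L-space knots in the SnapPy census \cite{BK}.

\subsection{The braid equation}

The augmentation variety of $\la(\beta)$ is defined by a condition on a product of braid matrices. In Subsection \ref{sub: braid homeos} we attach to each crossing a homeomorphism of $[0,k]$ instead, and we ask that the product of these be the identity. We call this the \emph{braid equation}. Each solution has a \emph{holonomy}, which lies in the group $\HH$ of increasing homeomorphisms of $\R$ that commute with the unit translation $T$. Write $T_r$ for translation by $r$.

We call $b\in\HH$ a \emph{boundary holonomy} of $K$ if the knot group has a representation in the group of germs of homeomorphisms at $+\infty$ that sends the meridian to $T$ and the longitude to $b^{-1}$. The next theorem explains what solutions of the braid equation are good for.

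\begin{theorem}\label{thm: equation}
Let $\beta$ be a positive word on $k\geq 2$ strands whose closure $K$ is a knot.
\begin{enumerate}
\item An element $b\in\HH$ is a boundary holonomy of $K$ if and only if the braid equation of $\beta$ has a solution with holonomy $b$. The holonomy may be based at any arc of the diagram.
\item If $r$ is rational and $T_r$ is a boundary holonomy of $K$, then $S^3_r(K)$ carries a co-oriented $\R$-covered taut foliation and has left-orderable fundamental group.
\end{enumerate}
\end{theorem}

By part (1), solvability depends only on the knot. We may therefore simplify $\beta$ until it ends in a clasp $\sigma_a^2$, and remove the clasp. On the Legendrian side this is a pair of pinching cobordisms, that is, one handle of a decomposable filling of $\la(\beta)$. We prove that solutions can be carried across such a handle while the slope increases by up to $2$. This accounts for the threshold $2g-1$, which is minus the Euler characteristic of the filling.

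\begin{theorem}\label{thm: holonomy}
Let $K$ be a positive braid knot of genus $g\geq1$. The following elements of $\HH$ are boundary holonomies of $K$:
\begin{enumerate}
\item the translations $T_r$ with $r\leq 0$;
\item every $b$ such that $b(t)>t$ for all $t$, and $b(t)<t+2g-1$ for at least one $t$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm: main} is immediate from Theorems \ref{thm: holonomy} and \ref{thm: equation}(2). It is essential that Theorem \ref{thm: holonomy} allows holonomies other than translations: the intermediate stages of the induction use strongly nonlinear ones.

The Legendrian picture organizes the proof, but no Floer theory enters it. Several ingredients have earlier sources. Removing clasps from positive braids goes back to Van Buskirk \cite{VB}; see also Baader-Dehornoy \cite{BD}. Lemma \ref{lemma: circle} is a version, with marked points, of the commutator estimates of Eisenbud-Hirsch-Neumann \cite{EHN}. The map $\varepsilon$ in Section \ref{section: pinching} is modeled on Thurston's leafwise earthquakes \cite{Thu}. The passage from a representation to a foliation follows ideas of Calegari \cite{Cal00} and Li \cite{Li}, and its key hypothesis is the connectedness of ascending and descending links, as in Bestvina-Brady \cite{BB}.

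\begin{remark}
We do not prove the whole L-space conjecture for surgeries on positive braid knots. It remains to treat slopes $r\geq 2g-1$ when $K$ is not an L-space knot, and to show in general that L-space surgeries are not left-orderable. \hfill $\Box$
\end{remark}

\subsection*{Organization} Section \ref{sec: prelims} collects what we need about positive braids, homeomorphisms of the line and foliations, and defines the braid equation. Section \ref{section: algebraic} proves Theorem \ref{thm: equation}(1). In Section \ref{section: pinching} we carry solutions across a clasp and deduce Theorem \ref{thm: holonomy}. Section \ref{section: geometric} builds the foliations and proves Theorem \ref{thm: equation}(2).

\section{Preliminaries on positive braids and their surgeries}\label{sec: prelims}

\subsection{Positive braid closures}

Let $\beta=\sigma_{a_1}\cdots\sigma_{a_w}$ be a positive word on $k\geq 2$ strands whose closure $K$ is a knot. Then every generator occurs in $\beta$. We orient $K$ along the braid. \emph{Level} $m$ is the slice of the diagram just after the $m$th crossing, and level $w$ is identified with level $0$. We number the positions $1,\dots,k$ so that, at $\sigma_a$, the strand entering at position $a$ passes under and leaves at position $a+1$.

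\subsubsection{The Wirtinger presentation}
The undercrossings cut $K$ into $w$ arcs. Each arc $i$ ends at one crossing. We write $o(i)$ for the arc passing over that crossing and $i^+$ for the arc that continues $i$. Thus a crossing $\sigma_a$ replaces the arcs $(i,o(i))$ in positions $(a,a+1)$ by $(o(i),i^+)$. The map $i\mapsto i^+$ permutes the arcs transitively. Since all crossings are positive, the knot group is
\begin{equation}\label{eq: Wirtinger}
G=\langle\, x_i \mid x_i\,x_{o(i)}=x_{o(i)}\,x_{i^+}\,\rangle .
\end{equation}
The blackboard longitude based at the arc $i$ is the positive word
$$W_i=x_{o(i)}\,x_{o(i^+)}\,x_{o(i^{++})}\cdots$$
with $w$ letters. The meridian and the Seifert longitude are $\mu=x_i$ and $\ell=W_ix_i^{-w}$. Up to conjugation this pair does not depend on $i$, and $(G,\mu,\ell)$ is an invariant of the oriented knot. For $r=p/q$ with $q>0$, the group $\pi_1(S^3_r(K))$ is the quotient of $G$ by the relation $\mu^p\ell^q=1$.

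\begin{lemma}\label{lemma: connected}
Let $i_*$ be an arc that ends at a crossing $\sigma_1$. Then every arc is sent to $i_*$ by some iterate of $o$. In particular, the graph on the set of arcs with edges $\{i,o(i)\}$ is connected. So is the graph with edges $\{i^+,o(i)\}$.
\end{lemma}

\begin{proof}
Walk forward along the diagram, and step from $i$ to $o(i)$ whenever the current arc $i$ ends. On entering $\sigma_a$ at position $a$ or $a+1$, we leave at position $a$. Our position therefore never increases. Since every generator occurs, it eventually equals $1$, and from then on we visit each arc that ends at a crossing $\sigma_1$. For the second graph, walk backward and step from $i^+$ to $o(i)$. Now the position never decreases and eventually equals $k$, so all walks end up in the same cycle of arcs.
\end{proof}

\subsubsection{Clasps}

\begin{lemma}[cf. \cite{BD, VB}]\label{lemma: clasp exists}
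An oriented positive braid knot of genus $g\geq1$ is the closure of a positive word $\beta'\sigma_a^2$. The closure of $\beta'$ is a knot of genus $g-1$.
\end{lemma}

\begin{proof}
Among the positive words with the given closure, choose one with the fewest strands $k$, and then with the smallest sum of indices. Since $g\geq1$, we have $k\geq2$. The letter $\sigma_{k-1}$ occurs at least twice, for otherwise we could destabilize. So there are subwords $\sigma_a u\sigma_a$ in which all letters of $u$ have index less than $a$. Take a shortest one.

The word $u$ contains $\sigma_{a-1}$ at most once, since two consecutive occurrences would bound a shorter subword of the same kind. If $u=u'\sigma_{a-1}u''$, then $\sigma_au\sigma_a=u'\sigma_{a-1}\sigma_a\sigma_{a-1}u''$ has a smaller sum of indices, which is impossible. Hence $\sigma_a$ commutes with $u$, and after a cyclic rotation the word has the form $\beta'\sigma_a^2$. The word $\beta'$ has the same permutation, and its genus is given by the formula $2g-1=w-k$.
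\end{proof}

\subsection{Homeomorphisms of the line}

Recall that $\HH$ is the group of increasing homeomorphisms of $\R$ commuting with $T=T_1$. It is closed under convex combinations and pointwise minima. We write $b<b'$ if $b(t)<b'(t)$ for all $t$. Let $\GG$ be the group of germs at $+\infty$ of increasing homeomorphisms of $\R$. A germ that commutes with $T$ comes from a unique element of $\HH$, so we identify $\HH$ with the centralizer of $T$ in $\GG$.

\begin{definition}
An element $b\in \HH$ is a \emph{boundary holonomy} of $K$ if there is a homomorphism $\rho:G\to\GG$ with $\rho(\mu)=T$ and $\rho(\ell)=b^{-1}$.
\end{definition}

The set of boundary holonomies is an invariant of the oriented knot, and it is closed under conjugation in $\HH$.

We call $h\in\HH$ \emph{hyperbolic} if $h-\id$ has exactly two zeros modulo $1$ and changes sign at both.

\begin{lemma}\label{lemma: conjugate}
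Let $h,h'\in\HH$ be hyperbolic, with $h(0)>0$ and $h'(0)>0$. Then $\chi h\chi^{-1}=h'$ for some $\chi\in\HH$ with $\chi(0)=0$.
\end{lemma}

\begin{proof}
An increasing homeomorphism of an open interval without fixed points is conjugate to $T$ or $T^{-1}$ by an increasing map that sends any chosen point to $0$. This defines $\chi$ on the component of $\{h>\id\}$ containing $0$ and on the next component of $\{h<\id\}$. Extend it by continuity and periodicity.
\end{proof}

\subsection{Braid homeomorphisms}\label{sub: braid homeos}

A \emph{crossing datum} is a pair $D=(f,e)$, where $e\in\HH$ has $c:=e(0)>0$ and $f:[0,1]\to[0,c]$ is an increasing homeomorphism. It determines two increasing homeomorphisms $[0,2]\to[0,1+c]$:
$$\inn(s)=\begin{cases}s & s\leq1\\ 1+f(s-1)& s\geq1,\end{cases}\qquad\qquad \out(s)=\begin{cases}f(s) & s\leq1\\ e(s-1)& s\geq1.\end{cases}$$

\begin{definition}
The \emph{braid homeomorphism} $B_a(D)$ of $[0,k]$ is the identity outside $[a-1,a+1]$. On that interval, identified with $[0,2]$ by translation, it equals $\out^{-1}\circ\inn$.
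\end{definition}

For intuition, suppose that $G$ acts on the line with meridians moving points upward, and fix a point $z$. The two sides of a relation in \eqref{eq: Wirtinger} cut the segment from $z$ to $x_ix_{o(i)}z$ into two pieces in two ways. The braid homeomorphism compares them.

\begin{definition}
A \emph{solution of the braid equation} of $\beta$ is a choice of a datum $D_m$ at each crossing such that
\begin{equation}\label{eq: braid}
B_{a_w}(D_w)\circ\cdots\circ B_{a_1}(D_1)=\id .
\end{equation}
Let $(f_i,e_i)$ denote the datum at the crossing where the arc $i$ ends. The \emph{holonomy} of the solution, based at $i$, is
$$b=(e_i\,e_{i^+}\,e_{i^{++}}\cdots)^{-1}\,T^w,$$
where the product has $w$ factors.
\end{definition}

Equation \eqref{eq: braid} is unaffected by cyclic rotation of the word.

\begin{ex}
The datum $(\id,T)$ has $\inn=\out=\id$. Placing it at every crossing gives the \emph{trivial solution}, whose holonomy is the identity. It corresponds to the abelianization $G\to\Z$. \hfill $\Box$
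\end{ex}

\subsection{Taut foliations}\label{sub: foliations}

Our foliations are co-oriented and of class $C^0$; their leaves can be made smooth by \cite{Cal01}. A foliation is \emph{taut} if every leaf meets a closed transversal. We use the following standard facts about a taut foliation of a closed oriented 3-manifold $Y$; see \cite[Chapter 4]{Cal07}.

\begin{itemize}
\item $Y$ is irreducible or is $S^2\times S^1$.
\item The leaf space $\LL$ of the lifted foliation of the universal cover is a simply connected oriented 1-manifold, possibly non-Hausdorff, on which $\pi_1(Y)$ acts.
\item A positive transversal from a leaf $\zeta$ to a leaf $\zeta'$ of the lifted foliation embeds in $\LL$. Its image $[\zeta,\zeta']$ depends only on $\zeta$ and $\zeta'$.
\end{itemize}

The foliation is \emph{$\R$-covered} if $\LL\cong\R$. We also use the theorem of Boyer-Rolfsen-Wiest \cite[Theorem 1.1]{BRW}: if $Y$ is irreducible and $\pi_1(Y)$ acts nontrivially on $\R$ by increasing homeomorphisms, then $\pi_1(Y)$ is left-orderable.

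\section{Algebraic Proof of Theorem \ref{thm: equation}(1)}\label{section: algebraic}

In this section we show that a solution of the braid equation is the initial segment of a representation, and that the representation can be grown back from it. We first describe the local coordinates in which this is done.

\subsection{Charts and addresses}

Let $I$ be an interval $[0,L]$ with $0\leq L<\infty$, or $[0,L)$ with $0<L\leq\infty$. A \emph{chart} on $I$ is a continuous strictly increasing function $\theta:I\to[0,\infty)$ with $\theta(0)=0$. Given charts $\theta^o,\theta^+$ on $I$ and a datum $(f,e)$, extend $f$ to the interval $[0,1]\cup(1+\theta^o(I))$ by
\begin{equation}\label{eq: fhat}
\hat f=f\ \text{ on }[0,1],\qquad \hat f\big(1+\theta^o(z)\big)=e\big(\theta^+(z)\big)\ \text{ for } z\in I.
\end{equation}
Since $f(1)=e(0)$, the function $\hat f$ is continuous and strictly increasing. Its domain extends one unit beyond $\theta^o(I)$.

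\begin{definition}
A triple of charts $(\theta,\theta^o,\theta^+)$ \emph{obeys} the datum $(f,e)$ if $\theta=\hat f\circ\theta^o$.
\end{definition}

A $k$-tuple of charts $\Theta=(\theta_1,\dots,\theta_k)$ has an \emph{address map} $A_\Theta:I\to[0,k)\sqcup I$, computed as follows. Put $z_0=z$ and take $a=1,\dots,k$ in turn.
\begin{itemize}
\item If $\theta_a(z_{a-1})<1$, stop and set $A_\Theta(z)=a-1+\theta_a(z_{a-1})\in[0,k)$.
\item Otherwise define $z_a\in I$ by $\theta_a(z_a)=\theta_a(z_{a-1})-1$.
\end{itemize}
If the procedure never stops, set $A_\Theta(z)=z_k\in I$. Each step can be undone, so $A_\Theta$ is injective. If all the charts are onto $[0,\infty)$, then the image of $A_\Theta$ contains $[0,k)$. We let braid homeomorphisms act on $[0,k)\sqcup I$ by the identity on $I$.

\begin{lemma}\label{lemma: address}
\leavevmode
\begin{enumerate}
\item Suppose that $(\theta,\theta^o,\theta^+)$ obeys $D$, and that $\Theta'$ is obtained from $\Theta$ by replacing the entries $(\theta,\theta^o)$ in places $(a,a+1)$ by $(\theta^o,\theta^+)$. Then $A_{\Theta'}=B_a(D)\circ A_\Theta$.
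\item If $\Theta$ and $\Theta'$ agree except possibly in the first place, and $A_\Theta=A_{\Theta'}$, then $\Theta=\Theta'$.
\end{enumerate}
\end{lemma}

Assuming the lemma, we prove the two directions of the theorem. We say that a family of charts $\theta_i$ on $I$, one for each arc, obeys the data \emph{at $i$} if $(\theta_i,\theta_{o(i)},\theta_{i^+})$ obeys $(f_i,e_i)$. We write $\Theta^m$ for the tuple of charts of the arcs at level $m$, so that $\Theta^w=\Theta^0$.

\subsection{From representations to solutions}

Let $\rho$ realize $b$, with $(\mu,\ell)$ based at a chosen arc. Number the arcs $0,\dots,w-1$ along $K$, starting from that one. Put $u_0=1$ and $u_{i+1}=u_ix_{o(i)}$. Then $x_i=u_i^{-1}\mu u_i$ and $u_w=W_0$, and $\rho(W_0)=b^{-1}T^w$ lies in $\HH$.

Choose homeomorphisms representing the germs $\rho(u_i)$ and $\rho(x_i)$, with $\rho(u_0)=\id$, and choose a large integer $n$. For $z\geq0$ set
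$$\theta_i(z)=\rho(u_i)(n+z)-\rho(u_i)(n),\qquad X_i(z)=\rho(x_i)(n+z)-n.$$
If $n$ is large enough, then on $[0,\infty)$ we have
\begin{equation}\label{eq: intertwine}
\theta_i\circ X_i=T\circ \theta_i,\qquad \theta_i\circ X_{o(i)}=e_i\circ\theta_{i^+}.
\end{equation}
Here $e_i$ is a translation for $i<w-1$, and $e_{w-1}$ is $\rho(W_0)$ followed by a translation. As $\theta_0=\id$, the second equation gives $e_0e_1\cdots e_{w-1}=\rho(W_0)$.

Let $f_i$ be the restriction of $\theta_i\theta_{o(i)}^{-1}$ to $[0,1]$. By \eqref{eq: intertwine},
$$\theta_i\theta_{o(i)}^{-1}\big(1+\theta_{o(i)}(z)\big)=\theta_i\big(X_{o(i)}(z)\big)=e_i\big(\theta_{i^+}(z)\big).$$
So $(f_i,e_i)$ is a datum, and the charts obey the data at every arc. By Lemma \ref{lemma: address}(1), the left side of \eqref{eq: braid} fixes every point in the image of $A_{\Theta^0}$. This image contains $[0,k)$. We have therefore found a solution, and its holonomy based at the chosen arc is $\rho(W_0)^{-1}T^w=b$.

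\subsection{From solutions to representations}

Now fix a solution of the braid equation. After a cyclic rotation we may assume that the last letter of $\beta$ is $\sigma_1$. Let $i_*$ be the arc that ends there. The braid equation is used only in the following lemma.

\begin{lemma}\label{lemma: closure}
A family of charts that obeys the data at every $i\neq i_*$ also obeys it at $i_*$.
\end{lemma}

\begin{proof}
Let $\widetilde\Theta$ be obtained from $\Theta^{w-1}$ by replacing its first entry $\theta_{i_*}$ with $\hat f_{i_*}\circ\theta_{o(i_*)}$. Abbreviate $B_{a_m}(D_m)$ to $B^m$. Lemma \ref{lemma: address}(1) and \eqref{eq: braid} give
$$A_{\Theta^{w-1}}=B^{w-1}\cdots B^1A_{\Theta^0}=(B^w)^{-1}A_{\Theta^w}=A_{\widetilde\Theta}.$$
By Lemma \ref{lemma: address}(2), $\theta_{i_*}=\hat f_{i_*}\circ\theta_{o(i_*)}$.
\end{proof}

\begin{proposition}\label{prop: charts}
There are homeomorphisms $\theta_i$ of $[0,\infty)$ that obey the data at every arc.
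\end{proposition}

\begin{proof}
Consider families of charts, on any interval $I$, that obey the data at every arc and have $\theta_{i_*}(z)=z$. There is such a family on $I=\{0\}$. By Zorn's lemma there is one that is maximal under extension. Let $s_i\in[0,\infty]$ be the supremum of $\theta_i$. If $s_{o(i)}$ is finite, then it lies in the domain of $\hat f_i$, and so
\begin{equation}\label{eq: finite}
s_{o(i)}<\infty\quad\Longrightarrow\quad s_i=\hat f_i(s_{o(i)})<\infty .
\end{equation}

Suppose that $I=[0,L)$ with $L<\infty$. Then $s_{i_*}=L$ is finite. By Lemma \ref{lemma: connected} and \eqref{eq: finite}, every $s_i$ is finite. The family then extends to $[0,L]$ by continuity, contradicting maximality.

Suppose that $I=[0,L]$. Each $\hat f_i$ is already defined on $[0,1+s_{o(i)}]$. Extend $\theta_{i_*}$ as the identity to $[0,L+\eta]$. For $i\neq i_*$, extend $\theta_i$ by the formula $\theta_i=\hat f_i\circ\theta_{o(i)}$, using induction on the number of steps of $o$ needed to reach $i_*$. This is possible for small $\eta>0$. The functions $\hat f_i$ of the extended family extend the old ones, so the extended family obeys the data at each $i\neq i_*$. By Lemma \ref{lemma: closure} it also does so at $i_*$. This again contradicts maximality.

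Hence $I=[0,\infty)$ and $s_{i_*}=\infty$. If $s_i=\infty$, then $\hat f_i$ is unbounded, so $s_{i^+}=\infty$ by \eqref{eq: fhat}. Since $i\mapsto i^+$ is transitive, every $\theta_i$ is onto $[0,\infty)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm: equation}(1)]
Take charts as in Proposition \ref{prop: charts}, and let $X_i=\theta_i^{-1}T\theta_i\in\GG$. Since $\hat f_i=\theta_i\theta_{o(i)}^{-1}$, equation \eqref{eq: fhat} says that $\theta_iX_{o(i)}=e_i\theta_{i^+}$. As $e_i$ commutes with $T$, we get
$$X_{o(i)}X_{i^+}X_{o(i)}^{-1}=\theta_i^{-1}e_iTe_i^{-1}\theta_i=X_i .$$
So $x_i\mapsto X_i$ defines a homomorphism $\rho:G\to\GG$. Applying $\theta_iX_{o(i)}=e_i\theta_{i^+}$ once around the knot gives
$$\theta_i\,\rho(W_i)\,\theta_i^{-1}=e_ie_{i^+}e_{i^{++}}\cdots=b^{-1}T^w,$$
where $b$ is the holonomy based at $i$. The conjugate of $\rho$ by $\theta_i$ therefore sends $\mu$ to $T$ and $\ell$ to $b^{-1}$.
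\end{proof}

It remains to verify the two properties of the address map.

\begin{proof}[Proof of Lemma \ref{lemma: address}]
(1) The steps before place $a$ and after place $a+1$ are the same for both tuples, so we may assume that $k=2$ and $a=1$. Because the triple obeys $D=(f,e)$, every $y\in I$ falls into one of two cases:
\begin{itemize}
\item $\theta(y)<c$, and then $\theta^o(y)=f^{-1}(\theta(y))<1$;
\item $\theta(y)\geq c$, and then $\theta^o(y)\geq1$ and $\theta(y)=e(\theta^+(y'))$, where $\theta^o(y')=\theta^o(y)-1$.
\end{itemize}
Fix $z\in I$ and let $t=\theta(z)$.

Consider $\Theta=(\theta,\theta^o)$. If $t<1$, the address is $t$. Otherwise $\theta(z_1)=t-1$, and we apply the two cases to $y=z_1$. If $t<1+c$, the address is $1+f^{-1}(t-1)$. If $t\geq1+c$, it is the point $z_2\in I$ with $e(\theta^+(z_2))=t-1$.

Consider $\Theta'=(\theta^o,\theta^+)$, and apply the two cases to $y=z$. If $t<c$, the address is $f^{-1}(t)$. Otherwise $\theta^+(z_1)=e^{-1}(t)$. If $t<1+c$, the address is $1+e^{-1}(t)$. If $t\geq 1+c$, it is the point $z_2\in I$ with $\theta^+(z_2)=e^{-1}(t)-1=e^{-1}(t-1)$.

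So the two addresses are $\inn^{-1}(t)$ and $\out^{-1}(t)$ when $t<1+c$, and they are the same point of $I$ otherwise.

(2) Let $\theta_1$ and $\theta_1'$ be the first entries. The address of $z$ lies in $[0,1)$ exactly when $\theta_1(z)<1$, and it then equals $\theta_1(z)$. The same holds for $\theta_1'$, so the two charts agree wherever one of them is less than $1$. At any other $z$, the address determines $z_1$, because the address map of $(\theta_2,\dots,\theta_k)$ is injective. Thus $\theta_1(z)=1+\theta_1(z_1)$ and $\theta_1'(z)=1+\theta'_1(z_1)$ with the same $z_1$. Now use induction on $\lfloor\theta_1(z)\rfloor$.
\end{proof}

\section{Pinching Cobordisms and Boundary Holonomy}\label{section: pinching}

Throughout this section $\beta=\beta'\sigma_a^2$, where $\beta'$ has length $w'$. The closures of $\beta$ and $\beta'$ are knots $K$ and $K'$. Our goal is the following proposition, which carries boundary holonomies from $K'$ to $K$.

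\begin{proposition}\label{prop: step}
Let $b'$ be a boundary holonomy of $K'$. Suppose that $b\in\HH$ satisfies $b'<b$, and that $b(t)<b'(t)+1$ for at least one $t$. Then $b$ is a boundary holonomy of $K$.
\end{proposition}

\subsection{Solutions on a clasp}

\begin{lemma}\label{lemma: clasp solution}
Let $\varphi$ be an increasing homeomorphism of $\R$ with $\varphi(0)=0$, and suppose that $e=\varphi T\varphi^{-1}$ lies in $\HH$. Put $e'=\varphi^{-1}T\varphi$. Then $D=(\varphi|_{[0,1]},e)$ and $D'=(\varphi^{-1}|_{[0,1]},e')$ are crossing data, and $B_a(D')B_a(D)=\id$.
\end{lemma}

\begin{proof}
Conjugating $eT=Te$ by $\varphi^{-1}$ shows that $e'\in\HH$. Also $e(0)=\varphi(1)$ and $e'(0)=\varphi^{-1}(1)$. On $[0,\infty)$, the triple $(\id,\varphi^{-1},\id)$ obeys $D$, because $\varphi(1+\varphi^{-1}(z))=e(z)$. The triple $(\varphi^{-1},\id,\varphi^{-1})$ obeys $D'$, because $\varphi^{-1}(1+z)=e'(\varphi^{-1}(z))$. By Lemma \ref{lemma: address}(1), $B_a(D')B_a(D)$ fixes the address map of the pair $(\id,\varphi^{-1})$, whose image contains $[0,2)$.
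\end{proof}

Hence any solution for $\beta'$ extends to a solution for $\beta$, by placing $D$ and $D'$ at the two new crossings. We compute its holonomy.

Base the holonomy $b'$ for $\beta'$ at the arc in position $a$ at level $w'$. Starting there, follow $K'$ until it reaches position $a+1$ at level $w'$, and let $E_1$ be the ordered product of the maps $e_i$ at the undercrossings on the way. Let $E_2$ be the product over the rest of $K'$, so that $b'=(E_1E_2)^{-1}T^{w'}$. In $K$, the strand that enters the clasp at position $a$ passes under the first new crossing, and the other strand passes under the second. The holonomy of the extended solution is therefore
\begin{equation}\label{eq: new holonomy}
(e\,E_1\,e'\,E_2)^{-1}T^{w'+2}=b'\cdot E_1\,(Te'^{-1})\,E_1^{-1}\cdot(Te^{-1}).
\end{equation}

\begin{ex}
Start from the trivial solution for $\beta'$ and take $\varphi(t)=ct$ with $c>0$. Then $e=T_c$ and $e'=T_{1/c}$, and the new holonomy is $T_{2-c-1/c}$. \hfill $\Box$
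\end{ex}

\subsection{Increasing the slope}

We have no control over the point $E_1(0)$. The next lemma shows that none is needed.

\begin{lemma}\label{lemma: circle}
Let $d\in\HH$ satisfy $d>\id$ and $d(0)<1$, and let $y\in\R$ be arbitrary. Then $d=vu$ for some hyperbolic $u,v\in\HH$ with $u(0)<0$ and $v(y)>y$.
\end{lemma}

Assuming the lemma, we prove the proposition.

\begin{proof}[Proof of Proposition \ref{prop: step}]
After conjugating $b$ and $b'$ by a translation, we may assume that $b(0)<b'(0)+1=b'(1)$. Then $d=b'^{-1}b$ satisfies $d>\id$ and $d(0)<1$. By Theorem \ref{thm: equation}(1) there is a solution for $\beta'$ with holonomy $b'$, based as above. Apply Lemma \ref{lemma: circle} with $y=E_1(0)$ to write $d=vu$.

The elements $u'=E_1^{-1}vE_1$ and $u^{-1}$ are hyperbolic, and both move $0$ upward. By Lemma \ref{lemma: conjugate} there is $\chi\in\HH$ with $\chi(0)=0$ and $\chi u'\chi^{-1}=u^{-1}$. Choose a fixed point $s\in(-1,0)$ of $u$, and define a homeomorphism $\varepsilon$ of $\R$ by
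$$\varepsilon=u^{-n}\quad\text{on }[s+n,s+n+1],\qquad n\in\Z.$$
It fixes $0$, commutes with $u$, and satisfies $\varepsilon T=Tu^{-1}\varepsilon$. Consequently
$$\varepsilon T\varepsilon^{-1}=Tu^{-1},\qquad \varepsilon^{-1}T\varepsilon=Tu.$$
Let $\varphi=\varepsilon\chi$. Then $\varphi(0)=0$, and
$$e=\varphi T\varphi^{-1}=Tu^{-1}\in\HH,\qquad e'=\varphi^{-1}T\varphi=T\chi^{-1}u\chi=Tu'^{-1}.$$
By Lemma \ref{lemma: clasp solution} and \eqref{eq: new holonomy}, the braid equation of $\beta$ has a solution with holonomy
$$b'\cdot E_1u'E_1^{-1}\cdot u=b'vu=b.$$
Theorem \ref{thm: equation}(1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma: circle}]
We use the following observation. Let $m$ and $M$ be continuous nondecreasing functions on a closed interval, with $m<M$ in its interior. Let $\tau$ increase linearly from $0$ to $1$ along the interval. Then $(1-\tau)m+\tau M$ is strictly increasing, and in the interior it lies strictly between $m$ and $M$. We call it the interpolation from $m$ to $M$.

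Since $d(0)<1$, we can choose $0<t_1<t_2<t_3$ with $d(t_3)<1$ and $y\notin d([t_2,t_3])+\Z$. Choose $t_4$ with $d(t_3)<t_4<1$. Define $u$ on $[t_1,t_1+1]$ as follows.
\begin{itemize}
\item On $[t_1,t_2]$, interpolate from $\id$ to $d$.
\item On $[t_2,t_3]$, take $d\circ\kappa$, where $\kappa$ is an increasing homeomorphism of this interval with $\kappa>\id$ in the interior.
\item On $[t_3,t_4]$, interpolate from $\max(t,d(t_3))$ to $\min(d(t),t_4)$.
\item On $[t_4,t_1+1]$, take an increasing homeomorphism of this interval that is less than $\id$ in the interior.
\end{itemize}
The pieces agree at their endpoints, so $u$ extends to an element of $\HH$. We have $u>\id$ on $(t_1,t_4)$ and $u<\id$ on $(t_4,t_1+1)$. Thus $u$ is hyperbolic, and $u(1)<1$ gives $u(0)<0$.

Modulo $1$, we have $u>d$ on $(t_2,t_3)$ and $u<d$ off $[t_2,t_3]$. Put $v=du^{-1}$, so that $v(u(t))-u(t)=d(t)-u(t)$. Then $v$ is hyperbolic, and $v>\id$ outside $u([t_2,t_3])+\Z=d([t_2,t_3])+\Z$. In particular $v(y)>y$.
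\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: holonomy}]
By Lemma \ref{lemma: clasp exists} we may take $\beta=\beta'\sigma_a^2$, where $K'$ has genus $g-1$. Part (1) follows from the example above and Theorem \ref{thm: equation}(1), since $2-c-1/c$ takes every value in $(-\infty,0]$.

We prove part (2) by induction on $g$. For $g=1$, apply Proposition \ref{prop: step} to $b'=\id$, the holonomy of the trivial solution.

Let $g\geq2$ and put $n=2g-3\geq1$. After conjugating by a translation, we may assume that $b(0)<n+2$. Let $b_1=(1-\tau)\id+\tau b$, with $\tau<1$ so close to $1$ that $b_1(0)>b(0)-1$. Then $\id<b_1<b$. Next choose $\alpha$ and $\eta\in(0,1)$ with
$$\max(1,b(0)-1)<\alpha<n+1-2\eta,$$
and choose $b_2\in\HH$ with $b_2(0)=\alpha$ and $b_2(1-\eta)=\alpha+\eta$. Since $b_2>1$ on $[0,1]$, we have $b_2>\id$.

Now let $b'=\min(b_1,b_2)$. It satisfies $b'>\id$ and $b'(1-\eta)<(1-\eta)+n$, so by induction it is a boundary holonomy of $K'$. It also satisfies $b'<b$ and $b(0)<b'(0)+1$. By Proposition \ref{prop: step}, $b$ is a boundary holonomy of $K$.
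\end{proof}

\section{Geometric Proof of Theorem \ref{thm: equation}(2)}\label{section: geometric}

Fix $r=p/q$ in lowest terms with $q>0$, and a homomorphism $\rho:G\to\GG$ with $\rho(\mu)=T$ and $\rho(\ell)=T_{-r}$. Each $\rho(x_i)$ is conjugate to $T$, so it moves all large numbers upward. We first build the foliation and then determine its leaf space.

\subsection{Construction of the foliation}

\begin{proposition}\label{prop: foliation}
The manifold $S^3_r(K)$ carries a co-oriented taut foliation with the following properties. The generators $x_i$ are represented by positively transverse loops with a common base point, and every leaf meets one of these loops.
\end{proposition}

\begin{proof}
We use the handle decomposition of the knot exterior $M$ that underlies the presentation \eqref{eq: Wirtinger}; see \cite[Section 6.2]{GS}. It has one $0$-handle $Z$, a $1$-handle for each arc, a $2$-handle for each crossing, and one $3$-handle. Let $N$ be the union of the handles of index at most $2$. Its boundary consists of the torus $\partial M$ and a sphere.

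\emph{Step 1: the $0$-handle.} The $1$-handle of $x_i$ leaves $\partial Z$ along a disk $P_i^+$ and returns along a disk $P_i^-$. Write $j=o(i)$. The $2$-handle of the relation $x_ix_j=x_jx_{i^+}$ meets $\partial Z$ in four bands:
\begin{itemize}
\item an \emph{initial} band, joining $P_i^+$ to $P_j^+$;
\item a \emph{final} band, joining $P_j^-$ to $P_{i^+}^-$;
\item two \emph{side} bands, joining $P_i^-$ to $P_j^+$ and $P_j^-$ to $P_{i^+}^+$.
\end{itemize}
Let $\Gamma^+$ be the union of the disks $P_i^+$ and the initial bands. Let $\Gamma^-$ be the union of the disks $P_i^-$ and the final bands. These are disjoint subsurfaces of the sphere $\partial Z$, and both are connected by Lemma \ref{lemma: connected}.

Enlarge $\Gamma^\pm$ to a disk $R^\pm$ by adding every complementary disk except the one that contains $\Gamma^\mp$. We call the added disks \emph{exposed}. The side bands run across the annulus between $R^-$ and $R^+$. We may therefore identify $Z$ with the product of a disk and an interval, so that $R^+$ is the top, $R^-$ is the bottom, and the side bands are vertical.

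\emph{Step 2: a foliation of $N$.} For each $\gamma\in G$, choose a homeomorphism $\rho_\gamma$ representing $\rho(\gamma)$. Below we use only finitely many of these maps and finitely many relations among them, and the list depends only on the handle decomposition. Fix $z$ so large that these relations hold wherever we use them and that $\rho_{x_i}(z)>z$ for all $i$. Choose a small $\eta>0$ with $\rho_{x_i}(z-\eta)>z+\eta$ for all $i$.

Write $Z=D^2\times[z-\eta,z+\eta]$. Write the $1$-handle of $x_i$ as $D^2\times[z+\eta,\rho_{x_i}(z-\eta)]$, in such a way that the $2$-handles are attached to it along vertical strips. In the universal cover, fix a lift of $Z$ and the lifts of the $1$-handles that start on it. Let $\Phi$ be the last coordinate on these, and define $\Phi$ on their translates by the rule $\Phi\circ\gamma=\rho_\gamma\circ\Phi$.

Lift the attaching annulus of a $2$-handle so that its initial band lies on the chosen lift of $Z$. The annulus consists of the initial band, the final band, and two strips that follow the words $x_ix_j$ and $x_jx_{i^+}$. The function $\Phi$ is constant on the two bands. Along each strip it increases strictly, from $z+\eta$ to
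$$z'=\rho_{x_i}\rho_{x_j}(z-\eta)=\rho_{x_j}\rho_{x_{i^+}}(z-\eta).$$
So we can write the $2$-handle as $[0,1]^2\times[z+\eta,z']$, attached along its top, its bottom and two opposite vertical faces, with $\Phi$ as its last coordinate.

Every handle is now a product, and every gluing is along horizontal or vertical faces and respects the level sets of $\Phi$. These level sets therefore define a co-oriented foliation of $N$. It is tangent to $\partial N$ along the exposed disks and transverse to $\partial N$ elsewhere.

\emph{Step 3: the $3$-handle.} The complement of the interiors of the exposed disks in $\partial N$ has a nonsingular one-dimensional foliation tangent to its boundary, so each of its components has Euler characteristic zero. The number of exposed disks in a component of $\partial N$ thus equals the Euler characteristic of that component. There are none on $\partial M$, and there are two on the sphere.

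The sphere lifts to the universal cover, where it meets finitely many handles, so $\Phi$ is a well-defined function on it. On the annulus between the two exposed disks, $\Phi$ is a topological submersion that is constant on each boundary circle. The annulus is therefore a product foliated by circles, with one exposed disk at the minimum of $\Phi$ and the other at the maximum. We fill in the $3$-handle as a product foliated by disks.

\emph{Step 4: the Dehn filling.} Take the lift of $\partial M$ that is stabilized by $\mu$ and $\ell$. Near a compact fundamental domain in it we have $\Phi\circ\mu=\Phi+1$ and $\Phi\circ\ell=\Phi-r$. Hence $\Phi$ descends to a topological submersion $\partial M\to\R/\tfrac1q\Z$, which is a fiber bundle because $\partial M$ is compact. The leaves on $\partial M$ are the components of its fibers. Their class lies in the kernel of the map $\mu\mapsto1$, $\ell\mapsto-r$, so they have slope $r$. We foliate the surgery solid torus by meridian disks and obtain a foliation of $S^3_r(K)$.

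Finally, represent $x_i$ by a loop that rises from the center of $Z$, runs through its $1$-handle, and rises through the lower half of $Z$ back to the center. This loop is positively transverse. Every leaf meets $Z$ or a $1$-handle, because this is true of the leaves in the $2$-handles, and the disks added in Steps 3 and 4 are attached to existing leaves. So every leaf meets one of the loops, and the foliation is taut.
\end{proof}

\subsection{The leaf space}

\begin{proposition}\label{prop: Rcovered}
The foliation of Proposition \ref{prop: foliation} is $\R$-covered.
\end{proposition}

\begin{proof}
Let $\zeta\in\LL$ be the leaf through a lift of the base point. Each positive word $u$ in the generators is represented by a positive transversal, so it determines an interval $[\zeta,u\zeta]$. This interval contains $u'\zeta$ for every prefix $u'$ of $u$. Define the ray
$$R_i=\bigcup_{n\geq0}\,[\zeta,x_i^n\zeta],$$
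on which $x_i$ acts as a translation. We claim that all the rays $R_i$ are equal.

In $\pi_1(S^3_r(K))$ we have $W_i^q=x_i^{qw-p}$. The exponent $qw-p$ is positive, since $\rho(W_i)$ is conjugate to $T_{w-r}$ and moves large numbers upward. Hence $R_i=\bigcup_n[\zeta,W_i^n\zeta]$. Put $j=o(i)$. The word $W_i^nx_j=x_jW_{i^+}^n$ is a prefix of $W_i^{n+1}$, which gives the first of the two equations
\begin{equation}\label{eq: rays}
R_i=[\zeta,x_j\zeta]\cup x_jR_{i^+},\qquad R_j=[\zeta,x_j\zeta]\cup x_jR_j .
\end{equation}
The second holds by definition.

Intervals in $\LL$ are determined by their endpoints, so any intersection of the rays is an initial segment of each of them. Let $R$ be the intersection of all the rays, and call an arc $i$ \emph{long} if $R_i\neq R$. We draw two conclusions from \eqref{eq: rays}.
\begin{enumerate}
\item If $j=o(i)$ is long, then $R_i\cap R_j$ strictly contains $R$. Indeed, it contains $[\zeta,x_j\zeta]\cup x_jR$, and $x_j$ translates the proper initial segment $R$ of $R_j$ forward.
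\item If $i$ is not long, then neither is $i^+$. Indeed, $j$ is not long by (1), so $R_i=R_j$. Comparing the two equations gives $R_{i^+}=R_j=R$.
\end{enumerate}
By (2), either no arc is long or every arc is. Suppose that every arc is long. By (1), each pair $R_i,R_{o(i)}$ shares an initial segment that strictly contains $R$. Initial segments of a ray are nested, and the graph with edges $\{i,o(i)\}$ is connected. So all the rays share such a segment, which contradicts the definition of $R$. This proves the claim.

The backward rays $R_i^-=\bigcup_n[x_i^{-n}\zeta,\zeta]$ satisfy
$$R^-_{i^+}=[x_j^{-1}\zeta,\zeta]\cup x_j^{-1}R^-_i,\qquad R_j^-=[x_j^{-1}\zeta,\zeta]\cup x_j^{-1}R_j^-.$$
The same argument, using the graph with edges $\{i^+,o(i)\}$, shows that they are all equal too.

The line $R_i^-\cup R_i$ is invariant under $x_i$ and does not depend on $i$, so it is invariant under the whole group. Every leaf meets one of the loops $x_i$, so the translates of the intervals $[\zeta,x_i\zeta]$ cover $\LL$. Hence this line is all of $\LL$.
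\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: equation}(2)]
Propositions \ref{prop: foliation} and \ref{prop: Rcovered} provide the foliation. The group $\pi_1(S^3_r(K))$ acts on $\LL\cong\R$ by increasing homeomorphisms, and the action is nontrivial because $x_i\zeta\neq\zeta$. The manifold is either irreducible, in which case its group is left-orderable by \cite[Theorem 1.1]{BRW}, or it is $S^2\times S^1$, whose group is $\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The translation $T_r$ is a boundary holonomy of $K$, by Theorem \ref{thm: holonomy}(1) if $r\leq0$ and by Theorem \ref{thm: holonomy}(2) if $0<r<2g-1$. Now apply Theorem \ref{thm: equation}(2).
\end{proof}

\begin{remark}
Theorem \ref{thm: equation}(2) places no restriction on $r$, so it also says something about L-space surgeries. In $\pi_1(S^3_r(K))$ we have $\mu=\kappa^q$ and $\ell=\kappa^{-p}$, where $\kappa$ is the core of the surgery torus. Suppose that this group acts on $\R$ by increasing homeomorphisms and that $\mu$ has no fixed point. Then $\kappa$ is conjugate to $T_{1/q}$, possibly after reversing the line, and so $T_r$ is a boundary holonomy. Hence, if a surgery on a positive braid knot is an L-space, the meridian has a fixed point in every such action of its fundamental group. \hfill $\Box$
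\end{remark}

\end{document}
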